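# Smooth and proper additive categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the fully dualizable cocomplete linear categories over an arbitrary commutative ring or connective $\mathbb E_\infty$-ring: they are the categories of twisted modules over finite étale algebras. This removes the G-ring hypothesis from a theorem of Stefanich. We also classify the larger class of smooth categories, in which finite étale algebras are replaced by commutative separable ones.

In the stable setting, we prove that a smooth and proper category over a connective base is compactly generated once it has a nondegenerate $t$-structure compatible with filtered colimits and products. Both results come from a finiteness theorem for almost modules.

## Introduction

Vector bundles are the dualizable objects among modules over a commutative ring $R$. One categorical level higher, the analogous role is played by the *fully dualizable* $R$-linear cocomplete categories. These are the values of two-dimensional framed field theories, and the invertible ones form a categorical Brauer group. The familiar examples come from algebras. However, the definition does not supply a single compact object, so it is not clear that algebras account for all examples.

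Toën [Toë12], Antieau–Gepner [AG14] and Lurie [SAG, Chapter 11] classified invertible categories under an assumption of compact generation. Stefanich [Ste23, Theorems 1.0.2 and 1.0.5] dropped this assumption when $\pi_0R$ is a G-ring, which is in particular a noetherian ring. He showed that fully dualizable categories are then twisted module categories over finite étale algebras. Over other rings his classification still assumes compact generation. Finiteness conditions of this kind do not always produce compact generators: Frolov [Fro26] recently refuted a conjecture of Ramzi with a smooth stable category that is not compactly generated.

Our purpose is to complete the classification over every base. We work with two kinds of coefficients at once.

- **(ab)** $R$ is a commutative ring and $\mathcal V_R$ is the ordinary category of $R$-modules.
- **(pst)** $R$ is a connective $\mathbb E_\infty$-ring and $\mathcal V_R$ is the $\infty$-category of connective $R$-modules.

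**Definition.** A dualizable $\mathcal V_R$-module $\mathcal C$ in $\mathcal Pr^L$ is *smooth* if its coevaluation has a colimit-preserving right adjoint, and *proper* if its evaluation has one. It is *fully dualizable* if it is both. We use the same words for stable categories, with all $R$-module spectra in place of $\mathcal V_R$.

For a commutative $R$-algebra $Z$ and an étale $\mathrm{GL}_1$-gerbe $\mathcal G$ on $\operatorname{Spec}Z$, let $\mathcal V_{Z,\mathcal G}$ be the twist of $\mathcal V_Z$ by $\mathcal G$. Recall that $Z$ is *separable* if it is projective over $Z\otimes_RZ$.

**Theorem A** (Theorem 4.5). *Let $R$ be arbitrary, in either setting.*

1. *The smooth $R$-linear categories are exactly the categories $\mathcal V_{Z,\mathcal G}$ with $Z$ a commutative separable $R$-algebra in $\mathcal V_R$.*
2. *Such a category is fully dualizable if and only if $Z$ is finite étale over $R$, and invertible if and only if $Z=R$.*

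Part (1) was known over fields [Ste23]. Part (2) has a consequence that does not mention categories.

**Corollary B** (Corollary 4.7). *Every $\mathbb G_m$-gerbe for the fpqc topology on a scheme is neutral étale locally.*

Smoothness and properness become much weaker conditions after stabilization. For example, they then hold for the path algebra of any finite acyclic quiver. Even these weaker conditions force projective generators to exist locally.

**Theorem C** (Theorem 3.2). *Let $R$ be a connective $\mathbb E_\infty$-ring and $\mathcal T$ a smooth and proper $R$-linear presentable stable category. Suppose that $\mathcal T$ has a nondegenerate accessible $t$-structure for which filtered colimits and products are $t$-exact. Then, étale locally on $R$, the category $\mathcal T$ is $t$-exactly equivalent to the modules over a connective algebra. In particular, $\mathcal T$ is compactly generated.*

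The idea behind the proofs is due to Levy, Liang and Sosnilo [LLS26]. Extending work of Roos [Roo65] and using [HS24], they show that a dualizable additive category consists of the almost modules for a connective ring $A$ and an idempotent ideal $I\subset\pi_0A$. Questions about generators thereby become questions about an ideal in an ordinary ring. We show that smoothness and properness imply, respectively, the following conditions.

- **(F1)** The two-sided ideal $I$ is finitely generated.
- **(F2)** For all $a,b\in I$, the set $a\,\pi_0(A)\,b$ lies in a finitely generated $\pi_0R$-submodule of $\pi_0A$.

**Theorem D** (Theorem 2.4). *Conditions (F1) and (F2) hold if and only if, étale locally on $R$, the category of almost modules is the module category of an algebra $B$ with $\pi_0B$ finite over the base.*

Condition (F2) says that elements of $I$ behave like compact operators, and the generator is obtained as a spectral projection. This needs no completion or approximation theorem, which is why no hypothesis on $R$ appears.

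Several ingredients have classical antecedents. Taylor and Raeburn–Taylor [Tay82, RT85] studied central separable algebras without unit and proved that they split étale locally. The invertible case of (ab) is close to their result once an almost presentation is available. Our reduction of a smooth category to its center is modelled on Auslander–Goldman [AG60], and the lifting of idempotents goes back to Azumaya [Azu51]. We do not treat stable categories without a $t$-structure, or the graded variants in [Ste23].

### Outline

Section 1 collects formal properties of smooth and proper categories and recalls almost presentations. Section 2 proves Theorem D. Section 3 verifies (F1) and (F2), and deduces Theorem C and the invertible case of Theorem A. Section 4 shows that a smooth category is invertible over its center, finishes the classification, and lists two questions.

### Conventions and notations

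- An *$R$-linear category* is a $\mathcal V_R$-module in $\mathcal Pr^L$. Dualizable cocomplete linear categories are automatically presentable [Ste23, §2.1], so this loses no generality.
- $\operatorname{Fun}_R$ denotes linear colimit-preserving functors. Mapping objects are taken in $\mathcal V_R$. In setting (ab), $\pi_0$ does nothing.
- An *internal left adjoint* is a linear functor with a colimit-preserving right adjoint. That adjoint is automatically linear, since the unit generates $\mathcal V_R$.
- An object $P$ is *compact projective* if $\operatorname{Hom}(P,-)$ preserves colimits. If this functor is also conservative, we call $P$ a *compact projective generator*. In that case $\mathcal C\simeq\mathrm{RMod}_{\operatorname{End}(P)}$ by Morita theory.
- An *étale cover* is a faithfully flat étale map. Étale $\pi_0R$-algebras lift uniquely to étale $R$-algebras [HA, §7.5]. Base change is written $\mathcal C_{R'}$.
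- By étale descent [SAG, Appendix D], the categories $\mathcal V_{Z,\mathcal G}$ are the $Z$-linear Grothendieck categories that become equivalent to the unit on an étale cover. They are invertible over $Z$.

## 1. Preliminaries: dualizable linear categories

This section fixes the two descriptions of a dualizable category that we will compare: one through its duality data, and one through almost modules.

### 1.1. Smoothness and properness

Let $\mathcal C$ be dualizable. Under the equivalence $\mathcal C^\vee\otimes_R\mathcal C\simeq\operatorname{Fun}_R(\mathcal C,\mathcal C)$, the coevaluation selects $\mathrm{id}_{\mathcal C}$ and the evaluation is the trace functor $\operatorname{tr}_{\mathcal C}$. Thus $\mathcal C$ is smooth exactly when $\mathrm{id}_{\mathcal C}$ is compact projective. The *center* of $\mathcal C$ is the $\mathbb E_2$-algebra $Z(\mathcal C)=\operatorname{End}(\mathrm{id}_{\mathcal C})$.

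**Lemma 1.1.**

1. *Invertible categories are smooth and proper. Each of the two properties is preserved by duals, tensor products, base change and passage to the heart.*
2. *For smooth $\mathcal C$ and $\mathcal D$, we have*
$$Z(\mathcal C^\vee)\simeq Z(\mathcal C),\qquad Z(\mathcal C\otimes_R\mathcal D)\simeq Z(\mathcal C)\otimes_RZ(\mathcal D),$$
$$Z(\mathcal C_{R'})\simeq Z(\mathcal C)\otimes_RR',\qquad Z(\mathcal C^\heartsuit)\simeq\pi_0Z(\mathcal C).$$
3. *If $\mathcal C$ is proper and $P\in\mathcal C$ is compact projective, then $\operatorname{End}(P)$ is a finite projective $R$-module.*
4. *Let $Z$ be a commutative $R$-algebra and $\mathcal C$ an invertible $Z$-linear category. If $Z$ is separable, then $\mathcal C$ is smooth over $R$. If $Z$ is finite projective over $R$, then $\mathcal C$ is proper over $R$.*

*Proof.* Tensor products and symmetric monoidal 2-functors preserve duality data and adjunctions. Base change and $\mathcal C\mapsto\mathcal C^\heartsuit=\mathcal C\otimes\mathrm{Ab}$ are such 2-functors. Since $Z(\mathcal C)=\mathrm{coev}^R\mathrm{coev}(R)$, this proves (1) and (2).

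For (3), the functor $P:\mathcal V_R\to\mathcal C$ is an internal left adjoint. So is the transpose $P^\vee:\mathcal V_R\to\mathcal C^\vee$ of its right adjoint. Hence $\mathrm{ev}\circ(P^\vee\otimes P)$ is an internal left adjoint $\mathcal V_R\to\mathcal V_R$. It sends $R$ to $\operatorname{End}(P)$, which is therefore compact projective.

For (4), let $\mathcal C^\vee$ be the inverse of $\mathcal C$ over $Z$. Duality data over $R$ are given by
$$\mathcal V_R\to\mathcal V_Z\simeq\mathcal C\otimes_Z\mathcal C^\vee\to\mathcal C\otimes_R\mathcal C^\vee,\qquad
\mathcal C^\vee\otimes_R\mathcal C\to\mathcal C^\vee\otimes_Z\mathcal C\simeq\mathcal V_Z\to\mathcal V_R.$$
In each composite, the first arrow is an extension of scalars, which is always an internal left adjoint. The last arrows are restrictions along $Z\otimes_RZ\to Z$ and $R\to Z$. Restriction along a finite projective map is an internal left adjoint. ∎

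### 1.2. Almost presentations

We now quote the structure theory on which everything else rests.

**Theorem 1.2.** *Let $\mathcal C$ be a dualizable $R$-linear category. In setting (ab) it is a Grothendieck abelian category, and in setting (pst) it is a separated Grothendieck prestable category. In both cases it satisfies $\mathrm{AB4}^*$ and $\mathrm{AB6}$.*

*Conversely, let $\mathcal C$ be an $R$-linear category with these properties, let $G$ be a generator, and put $A=\operatorname{End}(G)$. Then*
$$q=-\otimes_AG:\mathrm{RMod}_A\to\mathcal C$$
*has a fully faithful left adjoint $j$.*

In setting (ab), this combines [Ste23], [Kan24] and [Roo65]. In setting (pst), it is proved in [LLS26, Section 2] for dualizable additive categories. A dualizable $R$-linear category is one of these, being a retract of a compact projectively generated category [Ram24, Theorem 1.49].

The algebra $A$ lies in $\mathcal V_R$ and $q$ is linear. The functor $j$ is linear too, because the unit generates $\mathcal V_R$ under colimits. So $\mathcal C$ is a linear retract of $\mathrm{RMod}_A$. In particular, *a dualizable category is dualizable over every commutative ring over which it is linear*.

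**Definition 1.3.** We call the adjunction $j\dashv q$ an *almost presentation* of $\mathcal C$. Write $jq=-\otimes_AJ$ for an $A$-bimodule $J$, with counit $J\to A$. The *ideal* of the presentation is
$$I=\operatorname{im}(\pi_0J\to\pi_0A).$$

A module $M$ lies in $j(\mathcal C)$ exactly when $M\otimes_AJ\to M$ is an equivalence. In setting (pst), these are the connective almost $(A,I)$-modules of [LLS26, Section 3.3]. Presentations are stable under base change. For flat $R\to R'$, the new ideal is $I\otimes_{\pi_0R}\pi_0R'$.

**Lemma 1.4.**

1. *If $M\in j(\mathcal C)$ and $\pi_iM=0$ for $i<n$, then $\pi_nM=\pi_nM\cdot I$. In particular, $I=I^2$.*
2. *The functor*
$$\iota:\operatorname{Fun}_R(\mathcal C,\mathcal C)\to\mathrm{BMod}_A,\qquad F\mapsto jFq,$$
*is a fully faithful internal left adjoint. It sends $\mathrm{id}_{\mathcal C}$ to $J$, and its image contains $J\otimes_RJ$.*
3. *There is a natural equivalence $\operatorname{tr}_{\mathcal C}\simeq T\circ\iota$, where $T=A\otimes_{A\otimes_RA^{\mathrm{op}}}-$ is the trace functor of $\mathrm{RMod}_A$.*

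*In setting (pst), parts (2) and (3) remain true after stabilization.*

*Proof.* (1) The counit gives an isomorphism $\pi_nM\otimes_{\pi_0A}\pi_0J\cong\pi_nM$, which proves the first claim. For the second, take $M=J$ and map to $\pi_0A$.

(2) The right adjoint is $\rho(H)=qHj$. It preserves colimits, and $\rho\iota\simeq\mathrm{id}$ because $qj\simeq\mathrm{id}$. Moreover $\iota\rho(A\otimes_RA)=J\otimes_RJ$.

(3) By cyclicity of traces, $T(j\circ Fq)\simeq\operatorname{tr}_{\mathcal C}(Fq\circ j)\simeq\operatorname{tr}_{\mathcal C}(F)$.

The arguments for (2) and (3) apply verbatim to the stabilized adjunction. ∎

## 2. Finite almost categories

We first solve a problem about ordinary rings, and then transfer the answer to categories.

### 2.1. Idempotent ideals

In this subsection $R$ is a commutative ring, $A$ is an ordinary $R$-algebra, and $I=I^2$ is a two-sided ideal. Since $R$ need not be noetherian, a submodule of a finite module need not be finite. The next lemma gets around this.

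**Lemma 2.1.** *Assume (F2). Then the nonunital $R$-subalgebra $S$ generated by finitely many elements $a_1,\dots,a_n\in I$ is a finite $R$-module.*

*Proof.* Choose $m_1,\dots,m_s\in A$ whose span contains all the sets $a_iAa_j$. We may include the elements $a_i$ and $a_ia_j$ among the $m_l$. Express each $a_im_la_j$ as a linear combination of the $m$'s, and let $R_1\subset R$ be the subring generated by the coefficients. This ring is noetherian.

The module $M_1=\sum_lR_1m_l$ is stable under all the maps $m\mapsto a_ima_j$. It contains the words of length one and two in the $a_i$, hence every nonempty word. Therefore the $R_1$-span of these words is generated by finitely many of them. The same words generate $S$ over $R$. ∎

Nakayama's lemma cannot be applied to $I$ itself, since (F1) gives finite generation only as a two-sided ideal. Instead we place the equations witnessing $I=I^2$ inside a finite subalgebra, and apply it there.

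**Proposition 2.2.** *Assume (F1) and (F2). There are an étale cover $R\to R'$ and an idempotent $e$ that generates $I\otimes_RR'$ as a two-sided ideal of $A\otimes_RR'$. If $R$ is henselian local, one can take $R'=R$.*

*Proof.* Let $X$ be a finite set of generators of $I$. Then $I=I^3=IXI$, so every element of $X$ is a finite sum of products $axb$ with $a,b\in I$ and $x\in X$. Let $S\subset I$ be the nonunital subalgebra generated by $X$ and the finitely many $a$ and $b$ that occur. By Lemma 2.1, $\Lambda=R\cdot1+S$ is a finite $R$-algebra. It contains $S$ as an ideal, and
$$X\subset SXS.\tag{2.1}$$
It suffices to find, étale locally, an idempotent $e\in S$ with $X\subset\Lambda e\Lambda$.

Suppose first that $(R,\mathfrak m)$ is henselian local. Then $\mathfrak m\Lambda\subset\operatorname{rad}\Lambda$, and $\overline\Lambda=\Lambda/\operatorname{rad}\Lambda$ is semisimple artinian. The image of $S$ in $\overline\Lambda$ is therefore $\bar s\,\overline\Lambda$ for some $s\in S$ whose image $\bar s$ is idempotent.

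The finite commutative algebra $R[s]$ is a product of local rings. Let $e$ be the identity of the product of those factors in which $s$ is invertible. Then $e\in sR[s]\subset S$, and some power of $(1-e)s$ lies in $\mathfrak mR[s]$. The element $(1-\bar e)\bar s$ is thus both idempotent and nilpotent, so it vanishes. Consequently
$$S\subset e\Lambda+\operatorname{rad}\Lambda.$$

Put $Q=\Lambda/\Lambda e\Lambda$, and let $N$ be the image of $\Lambda X\Lambda$ in $Q$. It is a finite $R$-module, hence a finitely generated left $Q$-module. The image of $S$ lies in $\operatorname{rad}Q$, so (2.1) gives $N=(\operatorname{rad}Q)N$. By Nakayama's lemma $N=0$. That is, $X\subset\Lambda e\Lambda$.

For general $R$, apply this argument over the henselization of $R_{\mathfrak p}$ at a prime $\mathfrak p$. The identities $e^2=e$ and $X\subset\Lambda e\Lambda$ involve finitely many elements and equations. They therefore descend to an étale neighborhood of $\mathfrak p$. Finitely many such neighborhoods cover $\operatorname{Spec}R$, and we let $R'$ be their product. ∎

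### 2.2. Local generation by compact projectives

We return to a dualizable $R$-linear category $\mathcal C$, in either setting, with an almost presentation. An idempotent generating its ideal is all that Morita theory requires.

**Lemma 2.3.** *Suppose that $I$ is generated by an idempotent $e\in\pi_0A$. Then $eA$ lies in $j(\mathcal C)$ and is a compact projective generator of it.*

*Proof.* The image of $eA\otimes_AJ\to eA$ on $\pi_0$ is $eI=e\pi_0A$. Since $eA$ is projective, this map has a section. So $eA$ is a retract of an object of $j(\mathcal C)$, and belongs to $j(\mathcal C)$. It is compact projective there because $j$ is fully faithful and preserves colimits.

Let $M\in j(\mathcal C)$ be nonzero, with lowest nonzero homotopy group $\pi_nM$. By Lemma 1.4, $\pi_nM=\pi_nM\cdot e\cdot\pi_0A$. Hence
$$\pi_n\operatorname{Hom}(eA,M)=\pi_nM\cdot e\neq0.$$
Thus $\operatorname{Hom}(eA,-)$ detects zero objects of $\mathcal C$. It preserves limits and colimits, and $\mathcal C$ is abelian or prestable, so it is conservative. ∎

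We can now prove Theorem D, together with a descent statement.

**Theorem 2.4.** *The following are equivalent.*

1. *The ideal $I$ satisfies (F1) and (F2).*
2. *There is an étale cover $R\to R'$ such that $\mathcal C_{R'}\simeq\mathrm{RMod}_B$, for an algebra $B$ in $\mathcal V_{R'}$ with $\pi_0B$ finite over $\pi_0R'$.*
3. *The same holds for some faithfully flat map $R\to R'$.*

*If $\pi_0R$ is henselian local, one can take $R'=R$ in (2).*

*Proof.* (1)⇒(2). Both conditions are preserved by flat base change. By Proposition 2.2, we may therefore assume that $I$ is generated by an idempotent $e$. Lemma 2.3 gives $\mathcal C\simeq\mathrm{RMod}_B$ with $\pi_0B=e\,\pi_0(A)\,e$. By (F2), this lies in a finite module $M$. It then equals $eMe$, which is finite.

(2)⇒(3) is immediate.

(3)⇒(1). Every finitely generated submodule of $\pi_0A\otimes\pi_0R'$ lies in the base change of a finitely generated submodule of $\pi_0A$, and likewise for ideals inside $I\otimes\pi_0R'$. So (F1) and (F2) descend along faithfully flat maps, and we may assume $R'=R$.

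The image $P\in j(\mathcal C)$ of the generator $B$ is a finite projective $A$-module. Every map $P\to A$ factors through $J$. Conversely, $J$ receives a $\pi_0$-surjection from a sum of copies of $P$. So $I$ is the trace ideal of $\pi_0P$, which is finitely generated.

It also follows that each $a\in I$, viewed as an endomorphism of the right module $A$, factors through some $P^n$. For $a,b\in I$, the set $a\,\pi_0(A)\,b$ therefore lies in the image of a linear map $\pi_0\operatorname{Hom}(P^m,P^n)\to\pi_0A$. The source of this map is finite. ∎

## 3. Smooth and proper categories

In this section we translate the two halves of full dualizability into (F1) and (F2). The translation works equally well after stabilization, which yields Theorem C.

### 3.1. Finiteness of the ideal

Let $\mathcal W$ be $\mathcal V_R$ or, in setting (pst), the category of all $R$-module spectra. Put $\mathcal C_{\mathcal W}=\mathcal C\otimes_{\mathcal V_R}\mathcal W$.

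**Proposition 3.1.** *Let $\mathcal C$ be a dualizable $R$-linear category with an almost presentation.*

1. *If $\mathcal C_{\mathcal W}$ is smooth over $\mathcal W$, then (F1) holds.*
2. *If $\mathcal C_{\mathcal W}$ is proper over $\mathcal W$, then (F2) holds.*

*Proof.* We use the functors $\iota$ and $T$ of Lemma 1.4 over $\mathcal W$.

(1) The identity of $\mathcal C_{\mathcal W}$ is compact, and $\iota$ preserves compact objects. So $J$ is a compact bimodule. It is connective, so $\pi_0J$ is a finitely generated $\pi_0A$-bimodule. The same is true of its quotient $I$.

(2) Let $L=A\otimes_RA$ be the free bimodule, so that $T(L)=A$. For $a,b\in\pi_0A$, let $\varphi_{a,b}:L\to L$ send $1\otimes1$ to $a\otimes b$. On $\pi_0T(L)=\pi_0A$ it induces the map $r\mapsto bra$.

Put $Y=J\otimes_RJ$, and let $\kappa:Y\to L$ be induced by the counit. If $a,b\in I$, then lifting them to $\pi_0J$ gives a factorization $\varphi_{a,b}=\kappa\alpha$ with $\alpha:L\to Y$.

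We claim that $T(\alpha\kappa):TY\to TY$ factors through a compact connective $R$-module. Write $Y=\iota Y_0$. By properness, $T\iota\simeq\operatorname{tr}$ has a colimit-preserving right adjoint $U$. The module $TY$ is connective, so it is a filtered colimit of compact connective modules $M_\lambda$. The unit of the adjunction takes the form
$$\eta:Y_0\to UTY\simeq\operatorname*{colim}_\lambda UM_\lambda.$$
Since $L$ is compact and $\iota$ preserves colimits, $\iota(\eta)\circ\alpha$ factors through some $\iota UM_\lambda$. Hence so does $\iota(\eta)\circ\alpha\kappa$. This last map has source $\iota Y_0$, and $\iota$ is fully faithful, so the factorization comes from a map $Y_0\to UM_\lambda$. Passing to adjoints factors $T(\alpha\kappa)$ as
$$TY\to M_\lambda\to TY.$$
This proves the claim.

Now take $a,b,a',b'\in I$. Then
$$\varphi_{a,b}\,\varphi_{a',b'}=\kappa\circ(\alpha\kappa)\circ\alpha'.$$
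By the claim, the induced map $r\mapsto bb'ra'a$ on $\pi_0A$ factors through the finite module $\pi_0M_\lambda$. Every element of $I=I^2$ is a finite sum of products of two elements of $I$, so (F2) follows. ∎

### 3.2. Stable categories with a $t$-structure

Besides Proposition 3.1, we need two known results.

- A separated Grothendieck prestable category satisfying $\mathrm{AB4}^*$ is dualizable additive if its stabilization is dualizable [LLS26, Section 2].
- An $R$-linear presentable stable category is compactly generated if it becomes so on an étale cover of $R$ [DAG11, Theorem 6.1].

**Theorem 3.2.** *Let $\mathcal T$ be as in Theorem C. There are an étale cover $R\to R'$ and a connective $R'$-algebra $B$, with $\pi_0B$ finite over $\pi_0R'$, such that $(\mathcal T_{\ge0})_{R'}$ is the category of connective $B$-modules. The category $\mathcal T$ is compactly generated.*

*Proof.* The $t$-structure is right complete by the dual of [HA, Proposition 1.2.1.19]. Hence $\mathcal T$ is the stabilization of $\mathcal C=\mathcal T_{\ge0}$. Our hypotheses say that $\mathcal C$ is separated, Grothendieck prestable and satisfies $\mathrm{AB4}^*$. It is $R$-linear, because it is closed under colimits and $R$ is connective.

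The category $\mathcal T$ is dualizable over $R$, hence over the sphere. So $\mathcal C$ is dualizable additive and has an almost presentation. Proposition 3.1 and Theorem 2.4 give $R'$ and $B$. Then $\mathcal T_{R'}$ is the category of $B$-module spectra, and compact generation descends to $\mathcal T$. ∎

Over a field no cover is needed, and we obtain a recognition theorem for finite-dimensional algebras.

**Corollary 3.3.** *Let $k$ be a field and $\mathcal A$ a $k$-linear Grothendieck abelian category with exact products. If $D(\mathcal A)$ is smooth and proper over $k$, then $\mathcal A$ is the category of modules over a finite-dimensional $k$-algebra.*

*Proof.* Apply Theorem 3.2 to the standard $t$-structure, with $R'=k$ by Theorem 2.4, and pass to hearts. ∎

**Remark 3.4.** Properness cannot be omitted from Theorem 3.2. Frolov's example [Fro26] is the stable category of almost modules over a skew Laurent ring, so it has a $t$-structure of the required kind.

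### 3.3. Invertible categories

The same argument reduces invertible categories to classical Azumaya algebras.

**Proposition 3.5.** *In either setting, an invertible $R$-linear category is equivalent to $\mathcal V_{R,\mathcal G}$ for some gerbe $\mathcal G$.*

*Proof.* We may pass to étale covers freely. By Proposition 3.1 and Theorem 2.4, we may assume $\mathcal C=\mathrm{RMod}_B$. By Lemma 1.1(3), $B$ is finite projective over $R$.

The heart $\mathrm{RMod}_{\pi_0B}$ is invertible over $\pi_0R$. Thus $\pi_0B$ is a finite projective generator of its own category of bimodules, with center $\pi_0R$. In other words, it is an Azumaya algebra. After a further étale cover, it is a matrix algebra.

Let $e\in\pi_0B$ be an idempotent of rank one. Then $eB$ is a compact projective generator. The map $R\to\operatorname{End}(eB)$ is a map of finite projective modules and an isomorphism on $\pi_0$, so it is an equivalence. Hence $\mathcal C\simeq\mathcal V_R$. ∎

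**Remark 3.6.** If $\mathcal V_{R,\mathcal G}$ has a compact projective generator, this proof shows that $\mathcal G$ comes from an Azumaya algebra, so its class is torsion. Gerbes of infinite order therefore show that the cover in Theorem 2.4 is necessary.

## 4. Smooth categories and their centers

We now drop properness. The goal is to show that a smooth category is invertible over its center, so that Proposition 3.5 applies there.

### 4.1. The abelian case

Throughout this subsection we are in setting (ab). All dualizable categories that occur, including categories of endofunctors, are Grothendieck abelian by Theorem 1.2.

**Lemma 4.1.** *In a smooth category $\mathcal Y$ over a field $k$, every epimorphism splits.*

*Proof.* The category $\operatorname{Fun}_k(\mathcal Y,\mathcal Y)\simeq\mathcal Y^\vee\otimes_k\mathcal Y$ is generated under colimits by the functors $\phi(-)\otimes y$, where $y\in\mathcal Y$ and $\phi\in\operatorname{Fun}_k(\mathcal Y,\mathcal V_k)$. The identity is projective, so it is a retract of a direct sum of such functors. Each of them sends epimorphisms to split epimorphisms, because surjections of vector spaces split. The identity inherits this property. ∎

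This lets us test surjectivity onto the identity functor one closed point at a time.

**Lemma 4.2.** *Let $\mathcal X$ be a smooth $R$-linear category with center $R$, and let $f:F\to\mathrm{id}_{\mathcal X}$ be a morphism in $\operatorname{Fun}_R(\mathcal X,\mathcal X)$. If $f\otimes_RR/\mathfrak m\ne0$ for every maximal ideal $\mathfrak m$, then $f$ is an epimorphism.*

*Proof.* Suppose not. Since $\mathrm{id}_{\mathcal X}$ is compact, it has a simple quotient $p:\mathrm{id}_{\mathcal X}\to S$ with $pf=0$. By projectivity, the composite
$$R\to\operatorname{End}(S)\xrightarrow{\,p^*\,}\operatorname{Hom}(\mathrm{id}_{\mathcal X},S)$$
is surjective. The second map is injective, so the division ring $\operatorname{End}(S)$ is a quotient $k=R/\mathfrak m$ of $R$.

The objects killed by $\mathfrak m$ form the category $\operatorname{Fun}_k(\mathcal X_k,\mathcal X_k)$, which is smooth over $k$. In it, $S$ is a quotient of $\mathrm{id}_{\mathcal X_k}$, and hence a summand by Lemma 4.1. But $\operatorname{End}(\mathrm{id}_{\mathcal X_k})=k$ by Lemma 1.1(2). So $p\otimes k$ is an isomorphism and $f\otimes k=0$, a contradiction. ∎

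We apply this to the category of endofunctors.

**Proposition 4.3.** *Let $\mathcal C$ be a smooth $R$-linear category with center $Z$. Then $\mathcal C$ is invertible over $Z$, and $Z$ is separable over $R$.*

*Proof.* The ring $Z$ is commutative and acts on $\mathcal C$, so $\mathcal C$ is a dualizable $Z$-linear category. Put
$$\mathcal E=\operatorname{Fun}_Z(\mathcal C,\mathcal C),\qquad\Delta=\mathrm{id}_{\mathcal C}\in\mathcal E.$$
The category $\mathcal E$ is a full subcategory of $\operatorname{Fun}_R(\mathcal C,\mathcal C)$ closed under colimits. So $\Delta$ is compact projective in $\mathcal E$, and $\mathcal C$ is smooth over $Z$ with center $Z$. By Lemma 1.1, the same holds for $\mathcal E\simeq\mathcal C^\vee\otimes_Z\mathcal C$.

Consider the counit
$$f:\operatorname{Hom}(\Delta,-)\otimes_Z\Delta\longrightarrow\mathrm{id}_{\mathcal E}.$$
Its base change to a residue field $k$ of $Z$ is the corresponding counit for $\mathcal C_k$. That counit is an isomorphism on the object $\Delta_k$, which is nonzero since its endomorphism ring is $k$. By Lemma 4.2, $f$ is an epimorphism.

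Therefore $\Delta$ is a compact projective generator of $\mathcal E$, with endomorphism ring $Z$. The coevaluation $\mathcal V_Z\to\mathcal C^\vee\otimes_Z\mathcal C$ is thus an equivalence, and $\mathcal C$ is invertible over $Z$.

Now put $Z^e=Z\otimes_RZ$. The actions of $Z$ on source and target make $\operatorname{Fun}_R(\mathcal C,\mathcal C)$ a $Z^e$-linear category, and
$$\operatorname{Fun}_R(\mathcal C,\mathcal C)\simeq\operatorname{Fun}_{Z^e}(\mathcal C\otimes_RZ,\ Z\otimes_R\mathcal C).$$
Both arguments on the right are invertible over $Z^e$. So this category is invertible, hence proper, over $Z^e$. It contains the compact projective object $\Delta$. By Lemma 1.1(3), $\operatorname{End}(\Delta)=Z$ is projective over $Z^e$. ∎

### 4.2. The prestable case

In setting (pst) the center is at first only an $\mathbb E_2$-algebra. We use a theorem of Ramzi [Ram23]: on a homotopy commutative separable $\mathbb E_1$-algebra in $R$-modules, the space of $\mathbb E_d$-structures extending the given structure is contractible for $2\le d\le\infty$. In particular, a separable $\mathbb E_2$-algebra refines uniquely to an $\mathbb E_\infty$-algebra.

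**Proposition 4.4.** *Let $\mathcal C$ be a smooth $R$-linear category in setting (pst). Then $Z=Z(\mathcal C)$ is a separable $\mathbb E_\infty$-algebra over $R$, and $\mathcal C$ is invertible over $Z$.*

*Proof.* The heart $\mathcal C^\heartsuit$ is smooth over $\pi_0R$, with center $\pi_0Z$. By Proposition 4.3, there is a separability idempotent $e\in\pi_0Z\otimes_{\pi_0R}\pi_0Z$. It acts centrally on the smooth category $\mathcal E=\operatorname{Fun}_R(\mathcal C,\mathcal C)$ and splits it as a product $e\mathcal E\times(1-e)\mathcal E$. The object $\Delta=\mathrm{id}_{\mathcal C}$ lies in the first factor.

The heart of $e\mathcal E$ is $\operatorname{Fun}_{\pi_0Z}(\mathcal C^\heartsuit,\mathcal C^\heartsuit)$. By Proposition 4.3, it is generated by $\pi_0\Delta$. Since $\mathcal E$ is separated, any nonzero $M\in e\mathcal E$ has a lowest nonzero homotopy object $\pi_nM$. As $\Delta$ is projective,
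$$\pi_n\operatorname{Hom}(\Delta,M)=\operatorname{Hom}(\pi_0\Delta,\pi_nM)\neq0.$$
So $\Delta$ is a compact projective generator of $e\mathcal E$, and
$$e\mathcal E\simeq\mathrm{RMod}_Z.\tag{4.1}$$

A direct factor of a smooth category is smooth. By (4.1), $Z$ is therefore a projective $Z$-bimodule, that is, a separable algebra. Ramzi's theorem refines its $\mathbb E_2$-structure to an $\mathbb E_\infty$-structure. The action of the center then makes $\mathcal C$ a $Z$-linear category, necessarily dualizable over $Z$.

The map $Z\otimes_RZ\to Z$ is the projection onto the factor defined by $e$. Hence $\operatorname{Fun}_Z(\mathcal C,\mathcal C)\simeq e\mathcal E$. Now (4.1) says that the coevaluation of $\mathcal C$ over $Z$ is an equivalence. ∎

### 4.3. The classification

All the pieces of Theorem A are now in place.

**Theorem 4.5.** *In either setting, an $R$-linear category is smooth if and only if it is equivalent to $\mathcal V_{Z,\mathcal G}$, for a commutative separable algebra $Z$ in $\mathcal V_R$ and a gerbe $\mathcal G$ on $\operatorname{Spec}Z$. In that case $Z$ is its center. The category is fully dualizable if and only if $Z$ is finite étale over $R$, and invertible if and only if $R\simeq Z$.*

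*Proof.* By Propositions 4.3 and 4.4, a smooth category is invertible over its center $Z$, which is separable. Proposition 3.5, applied over $Z$, identifies it with $\mathcal V_{Z,\mathcal G}$.

Conversely, let $\mathcal C=\mathcal V_{Z,\mathcal G}$ with $Z$ separable. It is smooth over $R$ by Lemma 1.1(4). Its center is $Z$, because $\operatorname{Fun}_Z(\mathcal C,\mathcal C)\simeq\mathcal V_Z$ is a direct factor of $\operatorname{Fun}_R(\mathcal C,\mathcal C)$.

If $\mathcal C$ is also proper, so is $\operatorname{Fun}_R(\mathcal C,\mathcal C)$. Lemma 1.1(3) then shows that $Z=\operatorname{End}(\mathrm{id}_{\mathcal C})$ is finite projective over $R$. Being separable, it is finite étale. The converse is Lemma 1.1(4).

Finally, an invertible category has center $R$, and $\mathcal V_{R,\mathcal G}$ is invertible. ∎

In contrast with Frolov's example, smoothness of the connective part is by itself enough for compact generation.

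**Corollary 4.6.** *In setting (pst), the stabilization of a smooth $R$-linear category is compactly generated.*

*Proof.* On an étale cover $Z\to Z'$ of the center, it becomes the category of $Z'$-module spectra. Apply [DAG11, Theorem 6.1]. ∎

Our last application compares gerbes in different topologies.

**Corollary 4.7.** *The functor sending a commutative ring to its 2-groupoid of étale $\mathbb G_m$-gerbes satisfies faithfully flat descent. Consequently, every fpqc $\mathbb G_m$-gerbe on a scheme is neutral étale locally.*

*Proof.* Linear Grothendieck abelian categories satisfy faithfully flat descent [SAG, Appendix D], and base change is symmetric monoidal. So their invertible objects form an fpqc sheaf of 2-groupoids. By Theorem 4.5, this sheaf is the functor of étale $\mathbb G_m$-gerbes. The étale sheafification of $B^2\mathbb G_m$ is thus already an fpqc sheaf, and so agrees with its fpqc sheafification. ∎

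### 4.4. Questions

Exactness of products is what allowed us to pass to an ideal in an ordinary ring. We do not know how far it can be relaxed.

**Question 4.8.** Does compact generation in Theorem C persist if products only have finite cohomological amplitude?

Condition (F2) has an evident analytic counterpart, in which maps of finite rank are replaced by nuclear maps.

**Question 4.9.** What are the fully dualizable modules over the additively rigid categories $\mathrm{Nuc}(R)_{\ge0}$ studied in [LLS26]?
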